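\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sine}{\mathsf{Sine}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\large\bf CROSSING AND SELF-DIFFUSION IN THE INFINITE DYSON MODEL}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the large-scale motion of labelled particles in reversible systems of infinitely many Brownian motions on the line that are allowed to collide. We bound the self-diffusion constant from above by correlation functions, and from below by the conditional law of a single gap. The main application is the $\Sine_\beta$-reversible Dyson Brownian motion, with the labels given by its Dirichlet form. We show that it has a dynamical phase transition at $\beta=1$. A tagged particle is subdiffusive for $\beta\ge1$, while for every $0<\beta<1$ it rescales to a Brownian motion of variance $\sigma^2(\beta)\ge(1-\beta)/3$. We also find the critical exponent and amplitude: $\sigma^2(\beta)\sim\frac{\pi^2}{6}(1-\beta)$ as $\beta\uparrow1$.
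\end{abstract}
\tableofcontents

\section{Introduction}

A Brownian particle on the line that cannot pass its neighbours moves slowly. Among reflecting Brownian motions its variance grows like $t^{1/2}$ \cite{Har}. Under logarithmic repulsion it is slower still. Consider the infinite Dyson model
\begin{equation}\label{Dyson}
dX^i_t=dB^i_t+\frac\beta2\lim_{r\to\infty}\sum_{j\ne i:\ |X^i_t-X^j_t|<r}\frac{dt}{X^i_t-X^j_t},
\end{equation}
started from its equilibrium state $\Sine_\beta$. For $\beta=2$, Spohn \cite{Sp87} found that the variance of a particle grows like $\log t$.

Assiotis and Suzuki \cite{AS} proved that the $\Sine_\beta$-reversible diffusion of unlabelled particles has collisions exactly when $\beta<1$. They pointed out that the fate of the labels then becomes part of the problem. S.~Osada \cite{SO} has since constructed a labelled weak solution of \eqref{Dyson} for every $\beta>0$, using Dirichlet forms with no boundary condition imposed on the diagonal. It is then natural to ask whether the collisions have any macroscopic effect. They occupy a set of times of measure zero, and the equilibrium configuration is number-rigid on both sides of the threshold \cite{DHLM}.

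The aim of this paper is to show that they do, and to quantify the effect. Our general results concern the self-diffusion constant $\sigma^2$ of a translation-invariant reversible measure $\mu$. The first is an upper bound in terms of two correlation functions. The second is a lower bound in terms of the mean resistance that two neighbours meet when they change places. The third says that $\sigma^2$ governs the diffusive limit, both of one trajectory and of the empirical measure of all trajectories.

For $\mu=\Sine_\beta$ these results give
\[
\sigma^2(\beta)=0\quad\text{for }\beta\ge1,\qquad\qquad
\sigma^2(\beta)\ge\frac{1-\beta}{3}\quad\text{for }0<\beta<1 .
\]
So the collision threshold separates single-file motion from normal diffusion. The two general bounds match only up to a constant near the threshold. We close this gap with a relaxation estimate for the circular Dyson model that is uniform in the number of particles, and obtain
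\[
\sigma^2(\beta)\sim\frac{\pi^2}{6}\,(1-\beta)\qquad(\beta\uparrow1).
\]

\paragraph{Literature comparison}
The variational formula for $\sigma^2$ and the invariance principle for one particle are classical \cite{KV,DFGW,O98}. The law of large numbers for trajectories has an analogue for simple exclusion \cite{Rez}. We include a proof that covers both statements and allows collisions. The general theory leaves open whether $\sigma^2$ is positive.

Positivity is known for short-range systems in dimension at least two, where particles can go around each other \cite{Sp90,O98b}. The idea of bounding $\sigma^2$ from below by exchanging particles comes from those works. On the line, H.~Osada \cite{O16} proved that non-collision forces $\sigma^2=0$. Together with \cite{AS}, this essentially contains our case $\beta\ge1$. The finer scaling limit at $\beta=2$ is studied in \cite{OS}. The closest positive result we know is that of Grigorescu \cite{Gri}, for Brownian particles that interact only by partial reflection on contact. There the equilibrium is Poisson and the permeability is a parameter of the model. In \eqref{Dyson} the interaction is singular and of long range, and it determines the permeability itself. We know of no earlier result on self-diffusion for \eqref{Dyson} with $\beta<1$.

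The relaxation estimate combines the same-noise coupling of \cite{FS,BEYY} with the monotonicity of gaps discovered by Tsai \cite{Tsa}.

\subsection{Setting}

\paragraph{Configuration space terminology}
Let $\Theta$ be the space of locally finite counting measures on $\R$, with the vague topology, and let $\tau_\xi\theta=\theta(\cdot+\xi)$. Throughout, $\mu$ is a simple, translation-invariant, ergodic point process of intensity one, under which $\theta([0,1])$ has all moments.

A \emph{$k$-labelled configuration} is a pair $(x,\theta)$, where $x=(x_1,\dots,x_k)$ lists $k$ different particles of $\theta$. The Campbell measure $m_k$ is defined by $\int F\,dm_k=\int\sum_xF(x,\theta)\,\mu(d\theta)$. A function of a $1$-labelled configuration is \emph{stationary} if $f(x-\xi,\tau_\xi\theta)=f(x,\theta)$ for all $\xi$. Its Palm expectation is
\[
\la f\ra=\int\mathbf 1_{[0,1]}(x)\,f(x,\theta)\,dm_1 .
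\]
We often omit the argument $\theta$. Let $x^-<x<x^+$ be the neighbours of $x$, and let $g=x^+-x$ be the gap. We use three standard facts of Palm theory: $\la g\ra=1$; $\la f(x^+)\ra=\la f(x)\ra$; and a stationary $f$ with $f(x^+)=f(x)$ a.e.\ is a.e.\ constant. When they exist, $\rho_2(t)$ and $\rho_3(t,t')$ denote the correlation functions of $\mu$ at $(0,t)$ and $(0,t,t')$.

\paragraph{Test functions}
A function of $(x,\theta)$ is \emph{smooth} if it is $C^\infty$ in the positions of any finite set of particles, including where positions coincide. A label always moves with its particle. We write
\[
\nabla F=(\partial_yF)_{y\in\theta},\qquad |\nabla F|^2=\sum_{y\in\theta}(\partial_yF)^2 .
\]
Let $\cC_k$ be the class of smooth $F$ for which there is a bounded interval $I$ with the following properties: $F$ vanishes unless $x\in I^k$, it depends on $\theta$ only through $\theta|_I$, and its derivatives of each order $\ge0$ are bounded by a polynomial in $\theta(I)$. Let $\cS$ be the class of smooth stationary functions that depend only on $\theta|_{x+I}$ for some bounded $I$, with the same bounds in terms of $\theta(x+I)$.

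\paragraph{Dirichlet form}
On $L^2(m_k)$ consider
\[
\cE_k(F,F)=\frac12\int|\nabla F|^2\,dm_k,\qquad F\in\cC_k .
\]
Using tensor products, or all smooth local functions of finite energy, leads to the same closure. Indeed, one can truncate the function, cut off smoothly in $x$ and in the number of particles, and expand in a Fourier series in $x$.

Let $\mathbf X=(X^i)_i$ be a continuous process such that $\mathbf X_0$ enumerates a sample of $\mu$, and put $\theta_t=\sum_i\delta_{X^i_t}$. We call $\mathbf X$ a \emph{labelled diffusion of $\mu$} if the following holds for $k=1,2$. The form $\cE_k$ is closable with quasi-regular closure, and for distinct $i_1,\dots,i_k$, conditionally on $\mathbf X_0$, the process $((X^{i_1}_t,\dots,X^{i_k}_t),\theta_t)$ is the associated diffusion.

By \cite[Theorem 2.3 and Remark 4]{SO}, such a process exists whenever $\mu$ has a logarithmic derivative. By \cite[Theorem 2.4]{SO}, this is the case for $\Sine_\beta$ with any $\beta>0$, and $\mathbf X$ is then a weak solution of \eqref{Dyson}.

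\paragraph{Self-diffusion constant}
Define
\begin{equation}\label{var}
\sigma^2=\inf_{f\in\cS}\big\la|\nabla(x+f)|^2\big\ra\in[0,1].
\end{equation}
This is a functional of $\mu$ alone. Our bounds on it do not use the existence of the dynamics.

\subsection{Main results}

\paragraph{Subdiffusivity criterion}
We begin with the upper bound.

\begin{thm}[Upper bound]\label{thm:upper}
Suppose that $\rho_2$ and $\rho_3$ exist. For every bounded, compactly supported, measurable $s\ge0$ with $\int s=1$,
\[
\sigma^2\le2\int s(t)^2\rho_2(t)\,dt+\iint s(t)s(t')\rho_3(t,t')\,dt\,dt' .
\]
\end{thm}

\paragraph{Diffusivity criterion}
Under the Palm measure, let
\[
\eta=\tau_{(x+x^+)/2}(\theta-\delta_x-\delta_{x^+})
\]
be the remaining particles seen from the midpoint of the gap. Let $\nu$ be the law of $\eta$. Note that $g<r(\eta):=2\,\mathrm{dist}(0,\eta)$.

\begin{assumption}[Finite resistance]\label{ass}
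The conditional law of $g$ given $\eta$ has a density $p_\eta$, and, with the convention $0/0=0$,
\[
\cR:=\int\nu(d\eta)\int_0^\infty\frac{1}{p_\eta(t)}\Big(\int_t^\infty p_\eta\Big)^2dt<\infty .
\]
\end{assumption}

\begin{thm}[Lower bound]\label{thm:lower}
Under Assumption \ref{ass}, $\sigma^2\ge\dfrac{2}{3\cR}>0$.
\end{thm}

\paragraph{Scaling limit}
Put $X^{i,\eps}_t=\eps X^i_{t/\eps^2}$. Let $\mathsf W_\xi$ be the law on $C([0,\infty))$ of $\xi+\sigma B$, where $B$ is a standard Brownian motion.

\begin{thm}[Scaling limit]\label{thm:limit}
Let $\mathbf X$ be a labelled diffusion of $\mu$. Suppose that Assumption \ref{ass} holds or that $\sigma^2=0$. Then the following hold as $\eps\downarrow0$.
\begin{enumerate}
\item[(i)] For each $i$, the conditional law of $X^{i,\eps}$ given $\mathbf X_0$ converges weakly to $\mathsf W_0$, in probability.
\item[(ii)] If $\Phi$ is bounded and continuous on $C([0,\infty))$, and $\Phi(w)=0$ whenever $|w(0)|$ exceeds some constant, then
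\[
\eps\sum_i\Phi(X^{i,\eps})\longrightarrow\int_\R\mathsf W_\xi(\Phi)\,d\xi\qquad\text{in }L^1 .
\]
\end{enumerate}
\end{thm}

\subsection{Examples}

The following is our principal result. Write $\sigma^2(\beta)$ for the constant \eqref{var} of $\Sine_\beta$ with unit intensity.

\begin{thm}[Phase transition for $\Sine_\beta$]\label{thm:sine}
For every $\beta>0$, the conclusions of Theorem \ref{thm:limit} hold for the labelled diffusion of $\Sine_\beta$. Moreover:
\begin{enumerate}
\item[(a)] $\sigma^2(\beta)=0$ for $\beta\ge1$;
\item[(b)] $\sigma^2(\beta)\ge(1-\beta)/3$ for $0<\beta<1$;
\item[(c)] as $\beta\uparrow1$,
\[
\sigma^2(\beta)=\frac{\pi^2}{6}(1-\beta)+O\big((1-\beta)^{51/50}\big).
\]
\end{enumerate}
\end{thm}

\begin{remark}\normalfont\
\begin{itemize}
\item (Collision and crossing) By the dichotomy of \cite{AS}, the collision set of $\Sine_\beta$ has positive capacity if and only if $\sigma^2(\beta)>0$. In that case Theorem \ref{thm:limit}(ii) shows that particles pass through each other, and that a macroscopic colouring of the particles evolves by the heat equation. Relabelling the particles in increasing order at all times, as in \cite{CL}, therefore gives a different labelled process. The theorem does not concern that process.
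\item (Scope) The system starts in equilibrium, and the convergence in (i) is in probability with respect to the initial configuration. We have not tried to optimise the exponent $51/50$.
\end{itemize}
\end{remark}

For other convex pair potentials $\Psi$, the same bounds lead to the integral test $\int_0^1e^{\Psi}<\infty$; see Proposition \ref{prop:convex}.

\section{Proof of Theorem \ref{thm:upper}}

The test function is a smoothed rank of the labelled particle. By mollification and dominated convergence we may assume that $s$ is smooth. Put
\[
s_L(t)=L^{-1}s(t/L),\qquad k_L(t)=\int_{-\infty}^t(s-s_L),\qquad F=x-\sum_{y\ne x}k_L(y-x).
\]
Since $k_L\in C_c^\infty(\R)$, we have $F-x\in\cS$. Differentiation gives
\[
\partial_xF=\sum_{y\ne x}s(y-x)+\Big(1-\sum_{y\ne x}s_L(y-x)\Big),
\qquad
\partial_yF=-s(y-x)+s_L(y-x)\quad(y\ne x).
\]

By the ergodic theorem, $\sum_ys_L(y)\to1$ in $L^4(\mu)$ as $L\to\infty$. Shifting the argument by $x\in[0,1]$ and omitting the term $y=x$ changes this sum by at most $CL^{-2}\theta([-CL,CL])+CL^{-1}$. By Cauchy--Schwarz, the term in parentheses therefore tends to zero in $L^2$ of the Palm measure. Also $\la\sum_ys_L(y-x)^2\ra=O(1/L)$. Hence
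\[
\sigma^2\le\Big\la\Big(\sum_{y\ne x}s(y-x)\Big)^2+\sum_{y\ne x}s(y-x)^2\Big\ra .
\]
Expanding the square proves the theorem. \qed

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

Let $F=ax+f$ with $a\in\R$ and $f\in\cS$, and put $G=F(x^+)-F(x)$. Then $\la G\ra=a$.

Let $K_\eta(t)$ be the value of $F$ on the configuration $\eta+\delta_{t/2}+\delta_{-t/2}$, with the label on the particle at $t/2$. As $t$ runs from $-g$ to $g$, the two particles pass through each other and the unlabelled configuration returns to where it started. Since $K_\eta$ is smooth,
\begin{equation}\label{GK}
G=K_\eta(g)-K_\eta(-g)=\int_{-g}^gK_\eta'(t)\,dt .
\end{equation}

Let $Q(dt,d\eta)=p_\eta(|t|)\,dt\,\nu(d\eta)$. Under the Palm measure the pairs $(x,x^+)$ and $(x^-,x)$, seen from their midpoints, have the same law. The first corresponds to $t<0$ and the second to $t>0$. If $y$ is the partner of $x$, then $K'=\frac12(\partial_xF-\partial_yF)$. Therefore
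\begin{equation}\label{K34}
\int(K')^2\,dQ=\frac14\Big\la\sum_{y=x^\pm}(\partial_xF-\partial_yF)^2\Big\ra\le\frac34\la|\nabla F|^2\ra ,
\end{equation}
because the Laplacian of the path on three vertices has norm $3$.

Let $D$ be the set of $(t,\eta)$ for which the partner is the unique nearest particle to $x$. On $D$, at most one term of the sum in \eqref{K34} is present, so
\begin{equation}\label{K12}
\int_D(K')^2\,dQ\le\frac12\la|\nabla F|^2\ra .
\end{equation}

\begin{lemma}\label{lem:cross}
Let $h=h(g,\eta)$ be measurable with values in $[0,1]$. Set
\[
P_\eta(t)=\int_t^\infty h(t',\eta)p_\eta(t')\,dt',\qquad
\cR_h=\int\nu(d\eta)\int_0^\infty\frac{P_\eta(t)^2}{p_\eta(t)}\,dt .
\]
If $\cR_h<\infty$, then
\begin{equation}\label{cross}
\la|G|h\ra^2\le2\cR_h\int_{\{P_\eta(|t|)>0\}}(K')^2\,dQ .
\end{equation}
If $p_\eta/\varphi$ is non-increasing on $(0,r(\eta))$ for a fixed function $\varphi>0$ and $\nu$-a.e.\ $\eta$, then
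\begin{equation}\label{Rh}
\cR_h\le2\Big\la h\int_0^g\varphi(t)\int_0^t\frac{du}{\varphi(u)}\,dt\Big\ra .
\end{equation}
For $\varphi(t)=t^\beta$ with $\beta<1$, the right-hand side equals $\la g^2h\ra/(1-\beta)$.
\end{lemma}

\begin{proof}
By \eqref{GK} and Fubini's theorem,
\[
\la|G|h\ra\le\int\nu(d\eta)\int_\R|K_\eta'(t)|\,P_\eta(|t|)\,dt .
\]
Cauchy--Schwarz gives \eqref{cross}. Next, dropping $\eta$ from the notation,
\[
\int_0^\infty\frac{P^2}{p}=2\iint_{t<t'}h(t)p(t)\,h(t')p(t')\Big(\int_0^t\frac{du}{p(u)}\Big)dt\,dt' .
\]
Now use $h(t)\le1$ and $p(t)/p(u)\le\varphi(t)/\varphi(u)$ for $u<t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Take $h=1$ in \eqref{cross} and use \eqref{K34}. This gives
\begin{equation}\label{cross1}
\big\la|F(x^+)-F(x)|\big\ra^2\le\tfrac32\,\cR\,\la|\nabla F|^2\ra .
\end{equation}
For $a=1$ the left-hand side is at least $\la G\ra^2=1$.
\end{proof}

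\section{Proof of Theorem \ref{thm:limit}}

\subsection{Auxiliary lemmas}

We use the corrector method of homogenisation theory. Let $\mathcal H$ be the Hilbert space of stationary fields $Z(x,\theta)=(Z_y(x,\theta))_{y\in\theta}$ with $\la|Z|^2\ra<\infty$. Let $L^2_0$ be the space of stationary functions with $\la z^2\ra<\infty$. For $Z\in\mathcal H$ and $z\in L^2_0$, write $z=\nabla^*Z$ if
\[
\la Z\cdot\nabla f\ra=\la zf\ra\qquad\text{for all }f\in\cS .
\]

Let $V$ be the projection of the field $\nabla x$ onto the orthogonal complement of $\nabla\cS$. Then $V$ is a limit of fields $\nabla(x+f)$ with $f\in\cS$, and
\[
\nabla^*V=0,\qquad \la V_x(x)\ra=\la|V|^2\ra=\sigma^2 .
\]

\begin{lemma}\label{lem:div}
\begin{enumerate}
\item[(a)] Let $z=\nabla^*Z$, $k\in\{1,2\}$, $a\le k$ and $W\in\cC_k$. Then
\[
\int Z(x_a)\cdot\nabla W\,dm_k=\int z(x_a)\,W\,dm_k .
\]
\item[(b)] Under the hypotheses of Theorem \ref{thm:limit}, the function $V_x(x)-\sigma^2$ lies in the $L^2_0$-closure of the range of $\nabla^*$.
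\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $k=1$, the function $f(x,\theta)=\int W(x-\xi,\tau_\xi\theta)\,d\xi$ belongs to $\cS$. By translation invariance the two sides equal $\la Z\cdot\nabla f\ra$ and $\la zf\ra$. For $k=2$, summing $W$ over the other label gives an element of $\cC_1$, to which the first case applies.

(b) If $\sigma^2=0$, then $V=0$ and there is nothing to prove. Otherwise Assumption \ref{ass} holds. Let $\phi\in L^2_0$ be orthogonal to the range of $\nabla^*$. The orthogonal complement of the graph $\{(f,\nabla f):f\in\cS\}$ consists of the pairs $(\nabla^*Z,-Z)$. Hence $(\phi,0)$ lies in the closure of the graph: there are $f_n\in\cS$ with $f_n\to\phi$ and $\nabla f_n\to0$. By \eqref{cross1}, $\phi(x^+)=\phi(x)$ a.e., so $\phi$ is constant. The closure of the range thus contains every function of mean zero.
\end{proof}

Fix $k\in\{1,2\}$. Let $\|\cdot\|_\eps$ and $(\cdot,\cdot)_\eps$ be the norm and inner product of $L^2(\eps^km_k)$, for functions and for fields. For $u$ on $\R^k$ put $u_\eps(x,\theta)=u(\eps x)$. Let $A_\eps\ge0$ be the self-adjoint operator of the closure of $\eps^{-2}\cE_k$, and let $A=-\frac{\sigma^2}2\Delta$.

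\begin{prop}\label{prop:res}
For every $u\in C_c^\infty(\R^k)$,
\[
\big\|(1+A_\eps)^{-1}\big((1+A)u\big)_\eps-u_\eps\big\|_\eps\longrightarrow0 .
\]
\end{prop}

\begin{proof}
\textbf{1. A density cutoff.}
Choose a bounded interval $J$ with $\operatorname{supp}u\subset J^k$. Choose $0\le\psi\in C_c^\infty(\R)$ equal to $1$ on $J$, and $\chi\in C_c^\infty(\R;[0,1])$ equal to $1$ near $\int\psi$. Set
\[
S=\eps\sum_y\psi(\eps y),\qquad\Gamma=\chi(S).
\]
By the ergodic theorem, $\Gamma\to1$ in probability. Since $(\psi')^2\le C\psi$, we have $|\nabla\Gamma|\le C\eps^{3/2}$ everywhere. When $S\in\operatorname{supp}\chi$, there are at most $C/\eps$ particles in $\eps^{-1}J$. So for every stationary function or field $H$,
\begin{equation}\label{star}
\big\|H(x_a)\,\mathbf 1_{\{\eps x\in J^k,\ S\in\operatorname{supp}\chi\}}\big\|_\eps\le C\la|H|^2\ra^{1/2}.
\end{equation}

\medskip\noindent\textbf{2. An approximate solution.}
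Given $\delta>0$, choose $f\in\cS$ with $\la|\nabla(x+f)-V|^2\ra\le\delta^2$. Define
\[
U=\Gamma\Big(u_\eps+\eps\sum_{a\le k}(\partial_au)_\eps\,f(x_a)\Big)\in\cC_k .
\]
Below, $o(1)$ refers to $\eps\downarrow0$ with $\delta$ fixed, and the constant in $O(\delta)$ does not depend on $\eps$ or $\delta$. By \eqref{star}, in the norm $\|\cdot\|_\eps$,
\begin{equation}\label{U}
U=u_\eps+o(1),\qquad
\eps^{-1}\nabla U=\sum_a\Gamma(\partial_au)_\eps V(x_a)+O(\delta)+o(1).
\end{equation}

\medskip\noindent\textbf{3. The residual.}
Let $W\in\cC_k$ satisfy $\|W\|_\eps^2+\eps^{-2}\|\nabla W\|_\eps^2\le1$. All errors below are uniform in $W$. Apply Lemma \ref{lem:div}(a) to the field $V$ and the function $\Gamma(\partial_au)_\eps W$. The term containing $\nabla\Gamma$ is controlled by \eqref{star}, and we obtain
\[
\eps^{-1}\big(\Gamma(\partial_au)_\eps V(x_a),\nabla W\big)_\eps
=-\sum_{b\le k}\big(\Gamma(\partial_a\partial_bu)_\eps V_{x_b}(x_a),W\big)_\eps+O(\eps^{1/2}).
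\]
A term with $b\ne a$ is $O(\eps^{1/2})$, because
\[
\eps^2\int\mathbf 1_J(\eps x_a)\,V_{x_b}(x_a)^2\,dm_2\le\eps|J|\,\la|V|^2\ra .
\]
For $b=a$, use Lemma \ref{lem:div}(b) to write $V_x(x)=\sigma^2+\nabla^*Z+z$ with $\la z^2\ra\le\delta^2$. By \eqref{star}, the function $z$ contributes $O(\delta)$. By Lemma \ref{lem:div}(a) and \eqref{star}, the function $\nabla^*Z$ contributes
\[
-\big(Z(x_a),\nabla[\Gamma(\partial_a^2u)_\eps W]\big)_\eps=o(1).
\]
Combining these estimates with \eqref{U} gives
\[
(U,W)_\eps+\tfrac12\eps^{-2}(\nabla U,\nabla W)_\eps=\big(((1+A)u)_\eps,W\big)_\eps+O(\delta)+o(1).
\]
The function $(1+A_\eps)^{-1}((1+A)u)_\eps$ satisfies the same identity with no error. Since $\cC_k$ is a form core, it differs from $U$ by $O(\delta)+o(1)$ in $\|\cdot\|_\eps$. As $\delta$ is arbitrary, \eqref{U} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
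\textbf{1. Finite-dimensional distributions.}
Let $\mathcal B$ be the completion of $C_c^\infty(\R^k)$ for the norm
\[
\|u\|_{\mathcal B}^2=\int\sup_{|\xi'-\xi|_\infty\le1}|u(\xi')|^2\,d\xi .
\]
The maps $u\mapsto u_\eps$ from $\mathcal B$ to $L^2(\eps^km_k)$ are uniformly bounded for $\eps\le1$. On $\mathcal B$, $e^{-tA}$ is a strongly continuous contraction semigroup with core $C_c^\infty$. Proposition \ref{prop:res} and the Trotter--Kato theorem \cite[Chapter 1, Theorem 6.1]{EK} therefore give
\[
\|e^{-tA_\eps}u_\eps-(e^{-tA}u)_\eps\|_\eps\to0\qquad(u\in\mathcal B,\ t\ge0).
\]
Let $\Phi(w)=\prod_{j=0}^nu_j(w(t_j))$, where $0=t_0<\dots<t_n$ and $u_j\in C_c^\infty(\R^k)$. Let $X$ denote the labelled coordinates of the $k$-labelled diffusion. Iterating with the Markov property, we get
\begin{equation}\label{fdd}
\big\|\E_{(x,\theta)}\Phi(\eps X_{\cdot/\eps^2})-(\mathsf W_{\eps x_1}\otimes\dots\otimes\mathsf W_{\eps x_k})(\Phi)\big\|_\eps\to0 .
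\end{equation}

\medskip\noindent\textbf{2. Tightness.}
Let $k=1$. The coordinate $x$ is locally in the domain of the form, and $|\nabla x|=1$. The Lyons--Zheng decomposition \cite[Section 5.7]{FOT} gives $2(X_t-X_0)=B_t-\widehat B_t$ under the initial measure $m_1$. Here $B$ is a Brownian motion given the state at time $0$, and $\widehat B$ is a Brownian motion given the state at time $t$.

By translation invariance, the weights $\mathbf 1_{[0,1]}(X_0)$ and $\mathbf 1_{[0,1]}(X_t)$ give the same law to any translation-invariant functional of the path. So under the Palm measure both $B_t$ and $\widehat B_t$ are $N(0,t)$, and $X$ has stationary increments. Hence
\[
\la\E|X_t-X_s|^4\ra\le3|t-s|^2 ,
\]
and the rescaled displacements are tight.

\medskip\noindent\textbf{3. Conclusion.}
For $k=1$, translation invariance turns \eqref{fdd} into
\[
\int\Big\la\big|\E_{(x,\theta)}\Phi\big(\xi+\eps(X_{\cdot/\eps^2}-X_0)\big)-\mathsf W_\xi(\Phi)\big|^2\Big\ra\,d\xi\to0 .
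\]
The integrand is Lipschitz in $\xi$, uniformly in $\eps$, so it tends to zero at $\xi=0$. With tightness, this proves (i) under the Palm measure. The law of the initial configuration seen from $X^i_0$ is absolutely continuous with respect to the Palm measure, so (i) follows.

For (ii), first let $\Phi$ be a product as above. The mean of $\eps\sum_i\Phi(X^{i,\eps})$ converges to $\int\mathsf W_\xi(\Phi)\,d\xi$, by \eqref{fdd} with $k=1$. In the second moment, the diagonal terms contribute $O(\eps)$. The other terms converge to $(\int\mathsf W_\xi(\Phi)\,d\xi)^2$, by \eqref{fdd} with $k=2$ and the ergodic theorem. This proves (ii) for products.

By tightness, a general $\Phi$ can be replaced by a compactly supported continuous function of finitely many values of the path, with an $L^1$-error that is small uniformly in $\eps$. Such a function is a uniform limit of linear combinations of products with a common compact support.
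\end{proof}

\section{Examples}

\subsection{Auxiliary lemmas}

Consider the circular $\beta$-ensemble of $N\ge4$ points on $\R/N\Z$, lifted to a sequence with $x_{i+N}=x_i+N$. As $N\to\infty$ it converges in law to $\Sine_\beta$ \cite{KSt,Nak}. Denote its Palm expectation by $\la\cdot\ra_N$ and the corresponding $L^p$ norms by $\|\cdot\|_p$. Under the Palm measure, the gaps $g_i=x_{i+1}-x_i$, $i\in\Z/N\Z$, have the cyclically invariant density
\begin{equation}\label{gaps}
\text{const}\cdot\prod_{0\le i<j<N}\sin^\beta\frac{\pi(x_j-x_i)}{N}
\end{equation}
on the simplex $\{g_i>0,\ \sum_ig_i=N\}$. Let $q_N$ be the density of $g_0$.

Put $\gamma_j=\Gamma(1+j\beta/2)$, where $\Gamma$ is now Euler's function, and
\[
c_k(\beta)=(\pi\beta)^{\beta k(k-1)/2}\,\gamma_1^k\prod_{j=0}^{k-1}\frac{\gamma_j}{\gamma_{k+j}} .
\]
In particular $c_2$ is a smooth function of $\beta>0$, and
\begin{equation}\label{c2}
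c_2(\beta)=\frac{(\pi\beta)^\beta\,\Gamma(1+\beta/2)^3}{\Gamma(1+\beta)\,\Gamma(1+3\beta/2)},\qquad c_2(1)=\frac{\pi^2}6 .
\end{equation}
From now on, $C$ denotes an absolute constant. Correlation estimates of the type in (a) below are known \cite{For,AN}. We recall the argument because we need the exact constant.

\begin{lemma}\label{lem:static}
\begin{enumerate}
\item[(a)] The $k$-point correlation function is at most $c_{k,N}\prod_{a<b}|x_a-x_b|^\beta$, where $c_{k,N}\to c_k(\beta)$ as $N\to\infty$.
\item[(b)] For all integers $p,n\ge1$, we have $\la g_0^p\ra_N\le p!$ and $\operatorname{Var}(g_1+\dots+g_n)\le2n/\beta$.
\item[(c)] For $\beta\in[\frac12,1]$, $N\ge N_0(\beta)$ and $t>0$,
\[
c_{2,N}\,t^\beta(1-Ct)\le q_N(t)\le c_{2,N}\,t^\beta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The partition function of $n$ points, relative to the uniform probability measure, is $\gamma_n/\gamma_1^n$. The characteristic polynomial $\mathcal Z_n$ of the $n$-point ensemble satisfies
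\[
\E|\mathcal Z_n(1)|^{k\beta}=\prod_{j=0}^{n-1}\frac{\gamma_j\gamma_{j+2k}}{\gamma_{j+k}^2}
=\prod_{j=0}^{k-1}\frac{\gamma_j}{\gamma_{k+j}}\cdot\frac{\gamma_{n+k+j}}{\gamma_{n+j}} .
\]
Both formulas are cases of the Morris integral \cite[Chapter 4]{For}. With $e_a=e^{2\pi ix_a/N}$, the correlation function equals
\[
\frac{N!}{(N-k)!\,N^k}\,\frac{\gamma_1^k\gamma_{N-k}}{\gamma_N}\,\prod_{a<b}|e_a-e_b|^\beta\;\E\prod_{a=1}^k|\mathcal Z_{N-k}(e_a)|^\beta .
\]
By H\"older's inequality and rotation invariance, the last expectation is at most $\E|\mathcal Z_{N-k}(1)|^{k\beta}$. Also $|e_a-e_b|\le2\pi|x_a-x_b|/N$. These two bounds define $c_{k,N}$, and Stirling's formula gives its limit. Both bounds are asymptotically equalities when the points merge.

(b) The functions $\sin t$ and $(\sin t)/t$ are log-concave on $(0,\pi)$. So \eqref{gaps} is $\prod_ig_i^\beta$ times a log-concave function. By Pr\'ekopa's theorem, both $q_N(t)$ and $q_N(t)/t^\beta$ are log-concave. A positive log-concave random variable of mean one has $p$-th moment at most $p!$ \cite{BMP}.

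The Hessian of minus the logarithm of \eqref{gaps} is at least $\beta\operatorname{diag}(g_i^{-2})$. The Brascamp--Lieb inequality \cite{BL} therefore gives
\[
\operatorname{Var}(H)\le\beta^{-1}\Big\la\sum_ig_i^2(\partial_{g_i}H)^2\Big\ra_N .
\]
This proves the variance bound for $n\le N$. For larger $n$ use $\sum_ig_i=N$.

(c) In terms of the correlation functions of the $N$-point ensemble,
\[
\rho_2(t)-\int_0^t\rho_3(t',t)\,dt'\le q_N(t)\le\rho_2(t).
\]
By (a), the function $\ell(t)=q_N(t)/t^\beta$ thus satisfies $\ell\le\ell(0+)=c_{2,N}\le C$. Hence there is an absolute $t_1>0$ such that $g_0\le t_1$ has probability at most $1/4$. Since $g_0\le2$ has probability at least $1/2$, there is $t_0\in[t_1,2]$ with $\ell(t_0)\ge1/16$. Log-concavity now gives $\ell(t)\ge c_{2,N}e^{-Ct}$ for $t\le t_1$. For $t>t_1$ the claimed lower bound is trivial once $C\ge1/t_1$.
\end{proof}

The next lemma says that a function with a small gradient is almost uncorrelated with local observables, however many particles it depends on.

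\begin{lemma}[Relaxation]\label{lem:relax}
Let $\beta\in[\frac12,1]$ and $T\ge1$. Let $G$ be a smooth function on the closed simplex of gaps, and let $\nabla G$ be its gradient with respect to the $N$ positions. Let $h=h(g_{-1},g_0,g_1)$ take values in $[0,1]$ and be $\Lambda$-Lipschitz in each variable. Then
\[
\big|\la Gh\ra_N-\la G\ra_N\la h\ra_N\big|\le C\Lambda^{1/3}T^{-1/12}\|G\|_{3/2}+T^{1/2}\|\nabla G\|_2 .
\]
\end{lemma}

\begin{proof}
\textbf{1. Dynamics.}
Multiply \eqref{gaps} by $\exp(-\kappa\sum_i1/g_i)$ with $\kappa>0$, and renormalise to get a density $e^{-\mathcal U}$. It converges to \eqref{gaps} in total variation as $\kappa\downarrow0$. So it suffices to prove the lemma for $e^{-\mathcal U}$, uniformly in $\kappa$. The extra factor is log-concave, so Lemma \ref{lem:static}(b) still holds.

With $N$-periodic noise, the Langevin equation for $\mathcal U$ is
\[
dX_i=dB_i+\sum_{l\ge1}\big[b_l(X_i-X_{i-l})-b_l(X_{i+l}-X_i)\big]dt,
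\qquad b_l(t)=\frac{\beta}{2t}+\frac{\kappa\,\mathbf 1_{l=1}}{2t^2}.
\]
Near the boundary of the simplex, $\Delta\mathcal U=O(g_{\min}^{-3})$, while $|\nabla\mathcal U|^2$ is at least of order $g_{\min}^{-4}$. Thus $\mathcal U$ is a Lyapunov function, and the solution is global and strictly ordered. The gap process $g(t)$ is reversible for $e^{-\mathcal U}$. Denote its semigroup by $P_t$.

\medskip\noindent\textbf{2. Two contractions.}
Let $X$ and $X'$ have independent stationary initial gaps and the same noise. Their difference is an $N$-periodic solution of
\begin{equation}\label{lin}
\dot v_i=\sum_{j\in\Z\setminus\{i\}}a_{ij}(v_j-v_i).
\end{equation}
Here $a_{ij}=a_{ji}$ equals $\beta/[2(X_j-X_i)(X'_j-X'_i)]$, plus a positive term when $|i-j|=1$.

Let $v$ be any periodic solution of \eqref{lin}, and put $w_i=v_{i+1}-v_i$. Sums over $i$ run over one period. By symmetry of $a$,
\begin{equation}\label{l2}
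\frac d{dt}\sum_iv_i^2=-\sum_i\sum_{j\ne i}a_{ij}(v_j-v_i)^2\le-\beta\sum_i\frac{w_i^2}{g_ig_i'} .
\end{equation}
Taking differences in \eqref{lin} gives
\begin{align*}
\dot w_i=-2a_{i,i+1}w_i&+\sum_{j>i+1}\Big[(a_{i+1,j}-a_{ij})\sum_{m=i+1}^{j-1}w_m-a_{ij}w_i\Big]\\
&+\sum_{j<i}\Big[(a_{ij}-a_{i+1,j})\sum_{m=j}^{i-1}w_m-a_{i+1,j}w_i\Big].
\end{align*}
The differences of $a$ in this formula are $O(|j|^{-3})$. They are non-negative because the particles are ordered. So the formula defines a linear system on $\R^{\Z/N\Z}$ with non-negative off-diagonal coefficients.

This system conserves $\sum_iw_i$ for every periodic $w$. Indeed, let $v$ be a primitive of $w$. The right-hand side of \eqref{lin}, summed symmetrically about $i$, converges and is periodic in $i$, and $\dot w_i$ is its increment. The system is therefore the forward equation of a Markov chain. It follows that
\begin{equation}\label{l1}
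t\mapsto\sum_i|w_i(t)|\quad\text{is non-increasing.}
\end{equation}

\medskip\noindent\textbf{3. Decay of the difference.}
Split the initial difference $v=X(0)-X'(0)$ as $\bar v+\tilde v$, where $\bar v_i=\frac1n\sum_{j=0}^{n-1}v_{i+j}$. Let both parts evolve by \eqref{lin}, and denote their increments by $\bar w$ and $\tilde w$. By Lemma \ref{lem:static}(b), $\E(v_{i+j}-v_i)^2\le Cj$. Hence, at time $0$,
\[
\E|\bar w_i|\le Cn^{-1/2},\qquad\E\tilde v_i^2\le Cn .
\]
By \eqref{l1}, $\E\sum_i|\bar w_i(T)|\le CNn^{-1/2}$. For the other part we use \eqref{l1}, Cauchy--Schwarz, \eqref{l2} and $\E g_ig_i'\le2$:
\[
\E\sum_i|\tilde w_i(T)|\le\frac1T\Big(\E\int_0^T\sum_i\frac{\tilde w_i^2}{g_ig_i'}\,dt\Big)^{1/2}(2NT)^{1/2}\le CN\sqrt{n/T}.
\]
Take $n=\lceil\sqrt T\,\rceil$. By cyclic invariance,
\[
\E|g_i(T)-g_i'(T)|\le CT^{-1/4}.
\]
Since $g'(T)$ is stationary and independent of $g(0)$, this implies $\|P_Th-\la h\ra_N\|_1\le C\Lambda T^{-1/4}$. As $0\le h\le1$,
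\begin{equation}\label{L3}
\|P_Th-\la h\ra_N\|_3\le C\Lambda^{1/3}T^{-1/12}.
\end{equation}

\medskip\noindent\textbf{4. Conclusion.}
By reversibility,
\[
\la Gh\ra_N-\la G\ra_N\la h\ra_N
=\big\la G\,(P_Th-\la h\ra_N)\big\ra_N+\E\big[\big(G(g(0))-G(g(T))\big)\,h(g(0))\big].
\]
Bound the first term by H\"older's inequality and \eqref{L3}. For the second, the forward-backward martingale decomposition gives $\E\big(G(g(T))-G(g(0))\big)^2\le T\|\nabla G\|_2^2$.
\end{proof}

\subsection{The Dyson model}

\begin{proof}[Proof of Theorem \ref{thm:sine}]
The process $\Sine_\beta$ is simple and translation invariant. It is ergodic, and even tail trivial \cite[Theorem 1.1]{AS2}. The bounds of Lemma \ref{lem:static}(a) pass to the limit, with constants $c_k(\beta)$. They also bound all local moments uniformly in $N$. Hence the Palm measures converge weakly, which gives $\la g^2\ra\le2$ by Lemma \ref{lem:static}(b). For the same reason,
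\begin{equation}\label{conv}
\la|\nabla(x+f)|^2\ra_N\longrightarrow\la|\nabla(x+f)|^2\ra\qquad(f\in\cS).
\end{equation}

\medskip\noindent\textbf{The upper bound and the case $\beta\ge1$.}
In Theorem \ref{thm:upper} take
\[
s(t)=\frac{|t|^{-\beta}}{2I_\delta}\,\mathbf 1_{\{\delta<|t|<1\}},\qquad I_\delta=\int_\delta^1t^{-\beta}\,dt .
\]
On $[-1,1]$ we have $\rho_2(t)\le c_2|t|^\beta$ and $\rho_3(t,t')\le2^\beta c_3|tt'|^\beta$. So
\[
\sigma^2(\beta)\le c_2I_\delta^{-1}+2^\beta c_3I_\delta^{-2}.
\]
Let $\delta\downarrow0$. For $\beta\ge1$ this proves (a). For $\beta<1$ it gives
\begin{equation}\label{up}
\sigma^2(\beta)\le c_2(\beta)(1-\beta)+2c_3(\beta)(1-\beta)^2 .
\end{equation}

\medskip\noindent\textbf{The case $0<\beta<1$.}
We use the DLR equations \cite[Theorem 1.1]{DHLM}. Given the configuration outside a bounded interval, the number of points inside is determined, and their density is proportional to
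\[
\prod_{i<j}|x_i-x_j|^\beta\,\prod_i\lim_{L\to\infty}\prod_{z\text{ outside},\ |z|\le L}|1-x_i/z|^\beta .
\]
Now fix also the midpoint of two neighbours and all the other points, and let the interval increase to $\R$. We find
\[
p_\eta(t)\ \propto\ t^\beta\prod_{z\in\eta}\Big(1-\frac{t^2}{4z^2}\Big)^\beta,\qquad0<t<r(\eta).
\]
Thus $p_\eta(t)/t^\beta$ is non-increasing, and \eqref{Rh} gives
\[
\cR\le\frac{\la g^2\ra}{1-\beta}\le\frac2{1-\beta}.
\]
Assumption \ref{ass} holds, and Theorem \ref{thm:lower} gives (b). In view of (a), Theorem \ref{thm:limit} now applies for every $\beta>0$.

\medskip\noindent\textbf{The critical asymptotics.}
The choice $h=1$ in Lemma \ref{lem:cross} loses a constant factor. We instead concentrate $h$ on small isolated gaps, and use Lemma \ref{lem:relax} to show that $G$ still has mean close to $1$ there.

Put $\alpha=1-\beta$ and $\delta=\alpha^{1/50}$, with $\alpha$ small. Fix $F=x+f$ with $f\in\cS$. Take $N\ge N_0(\beta)$ so large that $F$ depends only on particles within distance $N/4$ of $x$. We claim that
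\begin{equation}\label{claim}
\mathsf e:=\la|\nabla F|^2\ra_N\ge c_{2,N}\,\alpha\,(1-C\delta).
\end{equation}
By \eqref{conv}, this gives $\sigma^2(\beta)\ge c_2(\beta)\alpha(1-C\delta)$. Together with \eqref{up} and \eqref{c2}, that proves (c). In proving \eqref{claim} we may assume that $\mathsf e\le c_{2,N}\alpha\le C\alpha$.

The argument of Section \ref{sec:lower} applies unchanged on the circle, with $\eta$ the other $N-2$ points. There
\[
p_\eta(t)\ \propto\ \sin^\beta\frac{\pi t}N\,\prod_{z\in\eta}\Big(\sin^2\frac{\pi z}N-\sin^2\frac{\pi t}{2N}\Big)^\beta ,
\]
so $p_\eta(t)/t^\beta$ is again non-increasing on $(0,r(\eta))$.

\smallskip\noindent\emph{Step 1: bounds on $G$.}
The function $G=F(x_1)-F(x_0)$ is smooth in the gaps, and
\[
\la G\ra_N=1,\qquad\|\nabla G\|_2\le2\sqrt{\mathsf e}\le C\sqrt\alpha .
\]
We have $p_\eta(t)\int_0^tp_\eta^{-1}\le t/\alpha$. So \eqref{GK} and Cauchy--Schwarz give, at $g_0=t$,
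\[
G^2\,p_\eta(t)\le\frac{2t}\alpha\int_\R K_\eta'(u)^2\,p_\eta(|u|)\,du .
\]
Multiply by $(1+t)^{-3}$, integrate, and use \eqref{K34}. This yields $\la G^2(1+g_0)^{-3}\ra_N\le C\mathsf e/\alpha\le C$. By H\"older's inequality and Lemma \ref{lem:static}(b),
\[
\la|G|^{3/2}\ra_N\le\la G^2(1+g_0)^{-3}\ra_N^{3/4}\,\la(1+g_0)^9\ra_N^{1/4}\le C .
\]

\smallskip\noindent\emph{Step 2: the weight.}
Let $h=h_0(g_0)h_1(g_{-1})h_1(g_1)$. Here $h_0$ equals $1$ on $[0,\delta-\delta^2]$ and $0$ on $[\delta,\infty)$, while $h_1$ equals $0$ on $[0,\delta]$ and $1$ on $[2\delta,\infty)$. Both are linear in between.

By Lemma \ref{lem:static}(a) with $k=3$, the event $\{g_0\le\delta,\ g_{-1}\wedge g_1\le2\delta\}$ has probability at most $C\delta^{2+3\beta}$. Since $c_{2,N}\ge1/C$, Lemma \ref{lem:static}(c) gives
\begin{equation}\label{hmom}
\la h\ra_N\ge\frac{c_{2,N}\,\delta^{1+\beta}}{1+\beta}(1-C\delta),
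\qquad
\la g_0^2h\ra_N\le\frac{c_{2,N}\,\delta^{3+\beta}}{3+\beta}.
\end{equation}
Apply Lemma \ref{lem:relax} with $\Lambda=\delta^{-2}$ and $T=\delta^{-44}$. By Step 1 and $\alpha=\delta^{50}$,
\[
|\la Gh\ra_N-\la h\ra_N|\le C\delta^{-2/3+11/3}+C\delta^{-22+25}\le C\delta^3 .
\]
As $\delta^3\le\delta^{2+\beta}$, the first bound in \eqref{hmom} also holds for $\la Gh\ra_N$.

\smallskip\noindent\emph{Step 3: conclusion.}
Where $h>0$ we have $g_0<\delta<g_{\pm1}$. Shrinking $g_0$ about its midpoint preserves these inequalities. So the set $\{P_\eta(|t|)>0\}$ of Lemma \ref{lem:cross} is contained in $D$. By \eqref{cross}, \eqref{K12} and \eqref{Rh},
\[
\la Gh\ra_N^2\le\frac{\mathsf e}{\alpha}\,\la g_0^2h\ra_N .
\]
Step 2 now gives
\[
\frac{\mathsf e}{\alpha}\ge c_{2,N}\,\frac{3+\beta}{(1+\beta)^2}\,\delta^{\beta-1}(1-C\delta)\ge c_{2,N}(1-C\delta).
\]
This is \eqref{claim}, and the theorem is proved.
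\end{proof}

\subsection{Convex pair potentials}

Let $\Psi$ be convex and non-increasing on $(0,\infty)$, and suppose that $e^{-\Psi}$ grows at most polynomially. For a canonical Gibbs state of the pair potential $\Psi(|\cdot|)$, the conditional density of a gap is
\begin{equation}\label{gibbs}
p_\eta(t)\ \propto\ \exp\Big(-\Psi(t)-\sum_{z\in\eta}\big[\Psi(|z|-\tfrac t2)+\Psi(|z|+\tfrac t2)-2\Psi(|z|)\big]\Big),\qquad0<t<r(\eta).
\end{equation}

\begin{prop}\label{prop:convex}
Suppose that $\mu$ satisfies \eqref{gibbs} and that $g$ has all moments. Suppose also that, for some constant $M$ and all $|t|,|t'|\le1$,
\[
\rho_2(t)\le Me^{-\Psi(|t|)},\qquad\rho_3(t,t')\le Me^{-\Psi(|t|)-\Psi(|t'|)} .
\]
Then $\sigma^2>0$ if and only if $\int_0^1e^{\Psi(t)}dt<\infty$.
\end{prop}

\begin{proof}
By convexity, $p_\eta e^{\Psi}$ is non-increasing. If the integral is finite, then $e^{-\Psi(t)}\int_0^te^\Psi$ is bounded by a polynomial in $t$. So $\cR<\infty$ by \eqref{Rh}, and Theorem \ref{thm:lower} applies.

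If the integral is infinite, put $I_\delta=\int_\delta^1e^\Psi$ and take $s(t)=e^{\Psi(|t|)}\mathbf 1_{\{\delta<|t|<1\}}/(2I_\delta)$ in Theorem \ref{thm:upper}. Then $\sigma^2\le M(I_\delta^{-1}+I_\delta^{-2})$, which tends to $0$ as $\delta\downarrow0$.
\end{proof}

\end{document}
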